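# Fully Dynamic Cut-Approximating Trees of Logarithmic Quality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goranci, Henzinger, Kiss, Momeni and Zöcklein maintain $j$-trees that preserve the cuts of a dynamic graph within a factor $(\log n)^{O(1/\varepsilon)}$, in $n^{\varepsilon}$ update time. We maintain trees of quality $O_\varepsilon(\log n)$, at cost $n^{\varepsilon}$ per unit of inserted or deleted capacity. As an expected distortion, this quality is optimal even for static graphs. For capacity ratio $n^{o(1)}$ we also obtain quality $\log^{1+o(1)}n$ with $n^{o(1)}$ update time. For arbitrary polynomial capacities we sample an $O_\varepsilon(\log n)$-quality tree in $mn^{\varepsilon}$ time, and improve the dynamic trade-off for trees. Finally, we maintain a constant approximation of the $s$–$t$ maximum flow value in fully dynamic unit-capacity graphs, in $n^\varepsilon$ update time.

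## 1. Introduction

All graphs are undirected. Write $H(S)$ for the capacity of the edges of $H$ leaving $S$. Following [10], a collection $\mathcal H$ of graphs on $V(G)$ *$\alpha$-preserves* the cuts of $G$ if

- $G(S)\le H(S)$ for all $S$ and all $H\in\mathcal H$, and
- each fixed $S$ satisfies $\min_{H\in\mathcal H}H(S)\le\alpha G(S)$ with high probability.

A *$j$-tree* is a rooted forest with at most $j$ roots, together with a graph on the roots, called its *core*. A tree is a $j$-tree for every $j$.

### Previous results

The main theorem of Goranci, Henzinger, Kiss, Momeni and Zöcklein [10] assumes polynomially bounded capacities and an oblivious adversary. It maintains $\log^{O(L)}n$ many $O(j)$-trees that $\tilde O(\log n)^L$-preserve cuts, in amortized time $(n/j)^{2/L}\log^{O(L)}n$. Their cores have $\tilde O(j)$ edges. For trees with update time $n^\varepsilon$, the quality is therefore about $(\log n)^{2/\varepsilon}$.

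Chen et al. [3] obtain quality $\tilde O(\log n)$ in $\tilde O(n^{2/3})$ time. Expander hierarchies [13, 2] obtain quality $n^{o(1)}$ in $n^{o(1)}$ time, deterministically and for all cuts at once. To my knowledge these are the best fully dynamic trade-offs, even for unit capacities. Likewise, the best general update time I know for a constant approximation of fully dynamic maximum flow is $\tilde O(n)$; see the discussion in [11].

Statically, Räcke [21] achieves expected quality $O(\log n)$ in polynomial time. Madry [17] achieves $(\log n)^{O(1/\varepsilon)}$ in $m^{1+\varepsilon}$ time. A single tree with Steiner nodes and quality $O(\log^2n\log\log n)$ can be built in near-linear time [1].

### New results

**Theorem 1.** For every constant $c\ge1$ there is $c_0>0$ such that the following holds for $\log^{-c_0}n\le\varepsilon\le1$. Let $G$ be an $n$-vertex multigraph with $m$ initial edges, positive integer capacities $u_e$, and total capacity always at most $n^c$. Under an oblivious sequence of edge insertions and deletions, one can explicitly maintain a random capacitated forest $T$ on $V(G)$ such that, at every time and for every $S$,
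$$G(S)\le T(S)\quad\text{always},\qquad \mathbb E\,T(S)\le 2^{\mathrm{poly}(1/\varepsilon)}\log n\cdot G(S).$$
Preprocessing takes expected time $O((m+n)n^\varepsilon)$. Inserting or deleting $e$ takes expected amortized time $O(u_en^\varepsilon)$.

The forest has no Steiner nodes, and it is a tree whenever $G$ is connected. The preprocessing time does not depend on the capacities. So the static case already gives Räcke's $O(\log n)$ cut guarantee in time $mn^\varepsilon$, for all polynomial capacities.

In the language of [10] we obtain the following.

**Corollary 2.** Fix $\varepsilon>0$ and let the capacities lie in $[1,U]$, with $U\le\mathrm{poly}(n)$. One can maintain $O(\log n)$ forests that $O_\varepsilon(\log n)$-preserve cuts, in expected amortized time $O(Un^\varepsilon)$. They give $O_\varepsilon(\log n)$-approximate all-pairs minimum cut and sparsest cut values in $O(\log^2n)$ query time. For $U=n^{o(1)}$ one can instead have quality $\log^{1+o(1)}n$ and update time $n^{o(1)}$.

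**Corollary 3.** Fix $L\ge2$ and $\varepsilon>0$. For arbitrary polynomially bounded capacities, one can maintain $\mathrm{polylog}(n)$ forests that $\tilde O(\log n)^L$-preserve cuts, in expected amortized time $O(n^{2/(L+1)+\varepsilon})$.

**Theorem 4.** Fix $\varepsilon>0$ and two vertices $s,t$ of a unit-capacity graph undergoing polynomially many oblivious updates. With high probability, one can maintain an $O_\varepsilon(1)$-approximation of the $s$–$t$ maximum flow value, in expected amortized time $O(n^\varepsilon)$.

**Scope.** For $U=n^{o(1)}$, and in particular for unweighted graphs, Corollary 2 removes the exponent $L$ from the quality in [10]. For large polynomial $U$, I prove only the smaller gain of Corollary 3, where the exponent for trees drops from $2/L$ to $2/(L+1)+\varepsilon$. As in [10], the adversary is oblivious and the upper bound is for each fixed cut.

### The idea, and credits

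The hierarchy of [10] loses a logarithmic factor per level, and these losses multiply. Each of our levels turns a graph $G_i$ into a forest $F_i$ and a contraction $G_{i+1}$ of much smaller total capacity. The forest loses $O(\log n)$, but it is never processed again. The contraction loses only a constant. The reason is that among $\Omega(\log n)$ consecutive scales of an FRT decomposition [8], one has constant cost. The logarithmic losses therefore add.

The proof uses several known ideas:

- multiplicative weights over FRT trees [21], with routing as in [9];
- averaging over a window of scales [7];
- contraction of boundary-linked clusters [5, 13];
- the exponential distance potential of [16], and fake edges as in [6];
- pruning by local flows [20, 22];
- random removal of Steiner nodes from trees [12];
- the reduction to a few batches of updates [19].

## 2. Conventions and tools

A *labelling* is a $\{0,1\}$-valued function $x$ on vertices. Put $H(x)=\sum_{vw\in H}u_{vw}|x_v-x_w|$, so that $H(S)=H(1_S)$. We write $H(S,P)$ for the capacity between disjoint sets, and $|\cdot|$ for the total weight of an edge set or a supply vector. Degrees are weighted, loops are discarded, and $b(S)=\sum_{v\in S}b(v)$. Real arithmetic has unit cost.

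Let $\delta=\varepsilon/c_1$, where $c_1\ge20$ depends only on $c$. Let $k$ and $K$ be the least powers of two with $k\ge n^\delta$ and $K\ge n^{\delta^2}$. Put
$$\lambda=\lceil\log_2n\rceil,\quad \eta=\frac1{k\lambda},\quad N=\Big\lceil\frac{c+4}{\delta}\Big\rceil,\quad A=2^N,\quad B=N+1 .$$

**From now on $O(\cdot)$ hides factors $2^{\mathrm{poly}(1/\delta)}$.** A product of $\mathrm{poly}(1/\delta)$ such factors is again such a factor. The exponent in $\mathrm{poly}(k)$ depends only on $c$. Taking $c_0$ small and $n$ large, we may assume that $\lambda$ and all hidden factors are at most $K$, and that $K^{10}\le k\le n^{1/10}$.

We use near-linear-time blocking flows [23] and three further published results.

**(F)** [8; 18, Theorem 2]. Given capacities $u$ and positive lengths $\ell$, one can find in expected near-linear time nested partitions $(\mathcal P_a)_{a\in\mathbb Z}$ such that the parts of $\mathcal P_a$ have diameter at most $2^a$ in the shortest-path metric, and
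$$\sum_a2^a\,\mathrm{cut}(\mathcal P_a)=O(\lambda)\sum_eu_e\ell_e .$$
Here $\mathrm{cut}$ is the capacity between different parts. To obtain this form, threshold an FRT ultrametric of each component at the powers of two, and repeat until the bound holds.

**(D)** [15, Theorem 1.1 and its path-reporting extension]. There is a deterministic fully dynamic distance oracle for polynomially bounded positive integer lengths. Its approximation is $2^{\mathrm{poly}(1/\delta)}$, its initialization time is $O(m^{1+\delta})$, and its update and query time is $O(n^\delta)$. It reports an approximate shortest path in additional time linear in the number of its edges. It requires $\delta\ge\log^{-c'}n$ for an absolute constant $c'>0$.

**(E)** On any number of vertices, one can build in linear time a bounded-degree multigraph in which every set of $t$ vertices, with $t$ at most half the total, has at least $t$ outgoing edges. These are the standard explicit expanders (see [6]) with edges duplicated.

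**Lemma 5 (weighted expanders).** Let $w$ assign positive multiples of $1/k$ to a set $X$. In linear time one can build a graph $\mathrm{Ex}(w)$ on $X$ whose weights are multiples of $1/k$, in which each $v$ has degree $O(w(v))$, and which satisfies
$$\mathrm{Ex}(w)(S)\ge\min\{w(S),w(X\setminus S)\}\quad\text{for all }S\subseteq X.$$

*Proof.* Scale $w$ to be integral. Let $q$ be the number of vertices, and put $a=\lceil w(X)/2q\rceil\le w(X)/q$. Call $v$ *light* if $w(v)<a$. The light vertices weigh at most $w(X)/2$ in total.

Give every other vertex $\lfloor w(v)/a\rfloor\ge w(v)/2a$ tokens. There are between $q/4$ and $2q$ tokens. Assign the light vertices to tokens, at most four to each. Join each light $v$ to the owner of its token by an edge of weight $w(v)$. Finally, put the graph (E) on the tokens with edge weight $6a$, and identify tokens with their owners. The degree bound is immediate.

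By symmetry, suppose $S$ owns $t$ tokens and that this is at most half of them. The non-light vertices of $S$ weigh at most $2at$. The light vertices assigned to these tokens weigh at most $4at$. The cut expander edges, of weight at least $6at$, pay for both. Every other light vertex of $S$ has its own edge cut. ∎

**Lemma 6 (retraction).** Let $T$ be a capacitated tree and $Z$ a nonempty set of nodes. One can contract edges at random, with exactly one node of $Z$ in each contracted piece, so that the resulting tree $T'$ on $Z$ satisfies $\mathbb E\,T'(y|_Z)\le8T(y)$ for every labelling $y$. The time is linear in the number of edges having an end outside $Z$.

If $\pi$ maps each node to the $Z$-node of its piece, then $T'(x)=T(x\circ\pi)$.

*Proof.* Treat each component of $T-Z$, with its incident edges, separately. We may thus assume that the nodes of $Z$ are leaves, and root the tree outside $Z$. Let $c(v)$ be the capacity of the parent edge of $v$. Let $\sigma(v)$ be the total capacity of its current child edges.

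Working bottom-up, contract a non-root node $v\notin Z$ into its parent whenever $\sigma(v)\le2c(v)$. Call the result $T_1$. Routing its edges along their paths in $T$ puts at most $2c(v)$ on the parent edge of $v$. Hence $T_1(y)\le2T(y)$. Every remaining non-root $v\notin Z$ has $\sigma(v)>2c(v)$.

Now each $v\notin Z$ independently chooses a child $w$ with probability $c(w)/\sigma(v)$, and we contract the chosen edges. By the triangle inequality,
$$T'(y|_Z)\le T_1(y)+\sum_{v\notin Z}\tfrac32\sigma(v)\,|y_v-y_{\pi(v)}| .$$
If $w$ lies $i\ge1$ levels below $v$, the path from $v$ to $\pi(v)$ uses the parent edge of $w$ with probability at most $2^{1-i}c(w)/\sigma(v)$. Summing over $i$ shows that the last sum has expectation at most $3T_1(y)$. ∎

## 3. Pruning

Let $H$ be a graph on $C$ with vertex weights $b$. Call $(H,b)$ *$\kappa$-linked* if
$$\min\{b(S),b(C\setminus S)\}\le\kappa H(S)\quad\text{for all }S\subseteq C .$$
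Call it *regular* if its edges weigh at least $\eta$, $b\ge1/k$, $b(C)\le4n^c$, and $\deg_H\le\Lambda b$. Here $\Lambda=O(k)$ is fixed by the construction in Lemma 8. Regularity passes to subgraphs.

**Lemma 7.** Let $(H,b)$ be regular and $\kappa$-linked, with $1\le\kappa=O(1)$. Let $D$ be a set of its edges. Let $d\ge0$ be an integral vector with $d(C)\le2n^c$, and put $t=|D|+d(C)$. One can deterministically find $P\subseteq C$ such that $C'=C\setminus P$ and $H'=(H-D)[C']$ satisfy:

- (a) $b(P)+H(P)=O(t)$.
- (b) $H(S)+d(S)\le AH'(S)+b(S)/2\kappa$ for all $S\subseteq C'$.
- (c) $H(S)\le2AH'(S)$ whenever $S\subseteq C'$ and $b(S)\le b(C'\setminus S)$. Moreover, $(H',b)$ is $2A\kappa$-linked.

The time is $\mathrm{poly}(k)$ times the smaller of $t$ and the size of $H$.

*Proof.* Put $\theta=1/(2A\kappa)$, $H_0=H-D$ and $\Delta_0=d+\deg_D$. For $i=0,\dots,N-1$ we remove a set $P_i$, giving $H_{i+1}=H_i-P_i$ and a new supply vector $\Delta_{i+1}$.

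*One step.* In $H_i$, give each $v$ supply $\Delta_i(v)$ and a sink of capacity $\theta b(v)$. Run $h+1$ phases of Dinic's algorithm, where $h=\lceil2k\Lambda/\theta\rceil$. Define the *layer* of a vertex as its residual distance from the vertices with unrouted supply.

Every vertex in layers $0,\dots,h$ has a saturated sink. These vertices therefore have $b$-weight at most $|\Delta_i|/\theta$ and total degree at most $\Lambda|\Delta_i|/\theta$. So for some $l<h$, the set $E_l$ of edges between layers $l$ and $l+1$ weighs at most $|\Delta_i|/2k$.

Let $P_i$ consist of layers $0,\dots,l$; it is empty if all supply was routed. For $v\notin P_i$ put $\Delta_{i+1}(v)=2\deg_{E_l}(v)$. Every edge leaving $P_i$, other than those of $E_l$, is saturated outwards. Hence
$$\theta b(P_i)\le|\Delta_i|,\qquad H_i(P_i)\le2|\Delta_i|,\qquad|\Delta_{i+1}|\le|\Delta_i|/k.\tag{1}$$

Let $S$ be a set of remaining vertices. All its supply is routed, and its net inflow from $P_i$ is at least $H_i(S,P_i)-\Delta_{i+1}(S)$. Flow conservation gives
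$$\Delta_i(S)+H_i(S,P_i)\le H_{i+1}(S)+\theta b(S)+\Delta_{i+1}(S).\tag{2}$$

*All steps.* Let $P=\bigcup_iP_i$. Since $H(P)\le|D|+\sum_iH_i(P_i)$, (1) gives (a).

We have $|\Delta_0|\le n^{c+2}$, so $|\Delta_N|<\eta$. Nonzero entries of $\Delta_N$ are at least $\eta$, so $\Delta_N=0$. Put $\Phi_i(S)=H_i(S)+\theta b(S)+\Delta_i(S)$. By (2), $\Phi_i(S)\le2\Phi_{i+1}(S)$. Hence $H(S)+d(S)\le\Phi_0(S)\le A\Phi_N(S)$, which is (b).

For $S$ as in (c), linkedness gives $b(S)\le\kappa H(S)$. Substituting into (b) gives $H(S)\le2AH'(S)$, and hence $b(S)\le2A\kappa H'(S)$.

*Time.* A phase scans only the supply vertices and the edges at vertices with saturated sinks. There are at most $\Lambda|\Delta_i|/(\theta\eta)$ such edges, and there are $\mathrm{poly}(k)$ phases. ∎

## 4. A decomposition with constant congestion

For $Q\subseteq V$ put
$$\mu_G(Q)=G(Q)+\deg_G(Q)/k .$$
This function is subadditive. The next lemma is the main step of the paper.

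**Lemma 8.** Let $Q$ be a nonempty set of non-isolated vertices, and let $\mu=\mu_G(Q)$. One can compute a random partition of $Q$ and, for each part $C$:

- the weights $b(v)=\deg_G(v)/k+G(\{v\},V\setminus C)$ for $v\in C$;
- a *witness graph* $H_C$ on $C$, each of whose edges either has an assigned path in $G$ between its ends or is marked *fake*;
- a capacitated tree $\mathcal T_C$ with leaf set $C$ and depth at most $\log_2k$.

They satisfy the following.

- (i) $b(Q)=O(K\mu)$.
- (ii) $H_C\supseteq G[C]$, and $(H_C,b)$ is regular and $1$-linked.
- (iii) $H_C(y|_C)=O(\mathcal T_C(y))$ for every labelling $y$ of $\mathcal T_C$. Conversely, every labelling $x$ of $C$ has an extension $y$ with $\mathcal T_C(y)\le2\lambda H_C(x)$.
- (iv) The fake edges weigh at most $\mu/k^2$ in total.
- (v) For every edge $e$ of $G$, the witness edges whose paths use $e$ have expected total weight $O(u_e)$.

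Properties (i)–(iv) always hold. The expected time is $\mathrm{poly}(k)$ times the number of edges incident to $Q$.

*Proof.* We work in $G[Q]$, whose total capacity is at most $k\mu/2$. If it has no edges, output singletons. Put $\tau(v)=\deg_G(v)/k+G(\{v\},V\setminus Q)$, so that $\tau(Q)=\mu$.

We run $R=\lambda k^6$ rounds. Each round builds a candidate output and tries to route it. Let $\varphi_e$ be the flow routed through $e$ so far, over all rounds, and put
$$w_e=2^{\varphi_e/(k^6u_e)},\qquad W=\sum_eu_ew_e .$$
Let $W_r$ be the value of $W$ at the start of round $r$, and put $\beta_r=W_r/(k\mu)$. During round $r$, edge $e$ has length $\ell_e=w_e+\beta_r$. Lengths never decrease.

Write $\mathrm{dist}_r$ for the metric at the start of round $r$, for $1\le r\le R+1$. At that moment $\sum_eu_e\ell_e\le2W_r$.

**Step 1: the candidate of round $r$.** Apply (F). At least $\log_2K\ge\delta^2\log_2n$ integers $a$ satisfy $W_r/(K\mu)\le2^a\le W_r/\mu$. One of them, $a^*$, therefore has
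$$2^{a^*}\mathrm{cut}(\mathcal P_{a^*})=O(W_r).$$
The candidate partition is $\mathcal P_{a^*}$.

Let $b_a(v)$ be $\tau(v)$ plus the capacity of the edges at $v$ cut by $\mathcal P_a$. Then $b_a$ is nonincreasing in $a$, $\tau\le b_a\le(k+1)\tau$, and $b=b_{a^*}$. Also $b_a(Q)=\mu+2\,\mathrm{cut}(\mathcal P_a)$, which gives (i).

Let $a_0=\lfloor\log_2\beta_r\rfloor$. The parts of $\mathcal P_{a_0}$ are singletons, and $1\le a^*-a_0\le\log_2k$. For $C\in\mathcal P_{a^*}$ define
$$H_C=G[C]+\mathrm{Ex}(b|_C)+\frac1\lambda\sum_{a=a_0+1}^{a^*}\ \sum_{X\in\mathcal P_a,\,X\subseteq C}\mathrm{Ex}(b_{a-1}|_X).$$
Its weights are multiples of $\eta$ and its degrees are $O(k\tau)$. So Lemma 5 gives (ii).

The nodes of $\mathcal T_C$ are the pairs $(X,a)$ with $X\in\mathcal P_a$, $X\subseteq C$ and $a_0\le a\le a^*$. For $a<a^*$, the node $(X,a)$ is joined to the level-$(a+1)$ node containing it, with capacity $b_a(X)$.

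**Step 2: proof of (iii).** Let $y$ label $\mathcal T_C$, and let $x=y|_C$. Write $y_a(v)$ for the label of the level-$a$ ancestor of $v$. Then
$$\mathcal T_C(y)=\sum_{a=a_0+1}^{a^*}\sum_{v\in C}b_{a-1}(v)\,|y_a(v)-y_{a-1}(v)|.\tag{3}$$
Put $\Gamma_a=\sum_{v\in C}b_{a-1}(v)|x_v-y_a(v)|$, so that $\Gamma_{a_0}=0$. Since $b_a$ is nonincreasing, $\Gamma_a\le\mathcal T_C(y)$.

By the degree bound of Lemma 5, $\sum_X\mathrm{Ex}(b_{a-1}|_X)(x)=O(\Gamma_a)$ and $\mathrm{Ex}(b|_C)(x)=O(\Gamma_{a^*})$. Routing the edges of $G[C]$ along the tree respects its capacities, so $G[C](x)\le\mathcal T_C(y)$. There are at most $\lambda$ levels, so $H_C(x)=O(\mathcal T_C(y))$.

Conversely, given $x$, label each internal node $(X,a)$ by the $b_{a-1}$-weighted majority of $x$ on $X$. Lemma 5 gives $\Gamma_a\le\sum_X\mathrm{Ex}(b_{a-1}|_X)(x)$. The $a$-th term of (3) is at most $\Gamma_a+\Gamma_{a-1}$. Hence $\mathcal T_C(y)\le2\lambda H_C(x)$.

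**Step 3: routing.** Each edge of $G[C]$ is its own path and is not counted in $\varphi$. Give the edges of $\mathrm{Ex}(b|_C)$ *scale* $a^*$, and those coming from $\mathrm{Ex}(b_{a-1}|_X)$ scale $a$. An edge $pq$ of scale $a$ has $\mathrm{dist}_r(p,q)\le2^a$. Summing over all parts,
$$\sum\text{weight}\cdot2^{\text{scale}}=O\Big(2^{a^*}b(Q)+\frac1\lambda\sum_{a\le a^*}2^ab_{a-1}(Q)\Big)=O(W_r).\tag{4}$$

Put $\rho=\lceil8/\delta\rceil$. For an edge $pq$ of scale $a$, we use a test with two possible outcomes. It either returns a simple path of current length $O(2^a)$, or certifies that the current distance exceeds $\rho2^a$.

To implement the test, start the oracle (D) afresh in each round, with lengths $\min\{k^2,\lceil\ell_e/\beta_r\rceil\}$. Pad the graph to at least $k$ vertices, and among parallel edges present the shortest. Each oracle length changes at most $k^2$ times. Let $\gamma=O(1)$ be the approximation factor.

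- If the estimate exceeds $2\gamma\rho2^a/\beta_r$, the true distance exceeds $\rho2^a$.
- Otherwise the oracle reports a path of oracle length $O(2^a/\beta_r)=O(k)<k^2$. It has $O(k)$ edges and no truncated length, so its true length is $O(2^a)$. We remove its cycles.

The oracle is deterministic, so it is harmless that its updates depend on its answers.

Process the edges that have a scale one at a time. While an edge has unrouted weight, run the test. If the test certifies a large distance, mark the unrouted weight fake. Otherwise send along the path the smaller of the unrouted weight and $k^6\min_{e\in\text{path}}u_e$, and update the lengths. Each piece becomes a separate parallel edge of $H_C$. All weights remain multiples of $\eta$.

**Step 4: congestion and time.** We have $2^z-1\le z$ on $[0,1]$. So a piece of weight $\omega$ and scale $a$ increases $W$ by at most
$$\omega k^{-6}\sum_{e\in\text{path}}w_e=O(\omega2^ak^{-6}).$$
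By (4), $W_{r+1}\le(1+O(k^{-6}))W_r$. Since $1\le W_1\le n^c$, we get $\log_2W_{R+1}=O(\lambda)$. As $w_e\le W$, the final flows satisfy
$$\varphi_e=O(\lambda k^6u_e)=O(Ru_e).\tag{5}$$

Every routed piece that does not finish its witness edge doubles some $w_e$. This happens $O(\lambda)$ times per edge $e$. The time bound follows.

**Step 5: few edges are fake.** Over all rounds, every scale satisfies $\beta_1\le2^a\le k\beta_R$. So only $O(\lambda)$ scales occur. Fix one scale $a$ and define
$$Z_r(v)=\sum_{z\in Q}k^{-\mathrm{dist}_r(v,z)/2^a}\in[1,n],\qquad \mathrm{drop}_r(v)=\ln\frac{Z_r(v)}{Z_{r+1}(v)}\ge0 .$$
We claim that every fake edge $pq$ of scale $a$ in round $r$ satisfies
$$\mathrm{drop}_r(p)+\mathrm{drop}_r(q)\ge\frac1{2k^2}.\tag{6}$$

Let $\pi_v$ be the probability distribution on $Q$ proportional to the terms of $Z_r(v)$. Since $\mathrm{dist}_r(p,q)\le2^a$, corresponding terms for $p$ and $q$ differ by a factor at most $k$. Hence $\pi_q\ge k^{-2}\pi_p$.

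Let $Q_v=\{z:\mathrm{dist}_{r+1}(v,z)>\rho2^{a-1}\}$. Since $\mathrm{dist}_{r+1}(p,q)>\rho2^a$, we have $Q_p\cup Q_q=Q$. Therefore $\pi_p(Q_p)+\pi_q(Q_q)\ge k^{-2}$.

No term of $Z(v)$ ever increases, and the terms of $Z_{r+1}(v)$ indexed by $Q_v$ total at most $nk^{-\rho/2}\le n^{-3}$. So
$$\mathrm{drop}_r(v)\ge1-Z_{r+1}(v)/Z_r(v)\ge\pi_v(Q_v)-n^{-3}.$$
Adding this for $v=p$ and $v=q$ proves (6).

In each round, $v$ has witness degree $O(k\tau(v))$. Also $\sum_r\mathrm{drop}_r(v)\le\ln n$. By (6), the fake weight over all rounds and scales is at most
$$O(\lambda)\cdot2k^2\cdot O(k\mu)\ln n\le\frac{R\mu}{2k^2}.$$
So at least half of the rounds satisfy (iv). Output a uniformly random one of these. By (5), the expected weight routed through $e$ is at most $u_e+2\varphi_e/R=O(u_e)$, which is (v). ∎

## 5. One level of the hierarchy

In this section $G$ undergoes at most $B$ *batches* of insertions and deletions. The initial graph and the batches are fixed in advance, and the batches are revealed one at a time. An inserted edge always counts as a new edge.

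### Clusters

A *cluster* consists of a vertex set $C$, a regular pair $(H_C,b)$, a tree $T_C$ on $C$, and a *centre* $o_C$. Put $\kappa_h=(2A)^{h+1}$ and $\kappa^*=\kappa_B=O(1)$. After $h$ batches we maintain:

- (I1) $(H_C,b)$ is $\kappa_h$-linked, and every edge of $H_C$ has a path in the current $G$.
- (I2) $G(S)\le\kappa_h\,(H_C(S)+b(S))$ for all $S\subseteq C$.
- (T1) If $o_C\in C$, then $T_C(x)\ge\kappa^*\big(H_C(x)+\sum_{v\in C}b(v)|x_v-x_{o_C}|\big)$ for all $x$.
- (T2) $\mathbb E\,T_C(x)=O(\lambda)H_C(x)$ for all $x$.

The expectation in (T2) is over the cluster's *private coins*, namely those used for its centre and its retractions.

Applying (I2) to a set $P\subseteq C$ and to its singletons, and using regularity, gives
$$\mu_G(P)=O(b(P)+H_C(P)).\tag{7}$$

**Procedure Build$(Q)$.** While $Q$ is nonempty, apply Lemma 8 to it. Prune each part by Lemma 7, with $\kappa=1$, $d=0$, and $D$ the fake edges. Every nonempty remainder becomes a cluster. Replace $Q$ by the union of the pruned sets.

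Before pruning, each part satisfies (I2) with constant $1$, and hence (7). Lemma 7(b,c) then gives (I1) and (I2) with $\kappa_0$ for the remainder.

By (7), Lemma 7(a) and Lemma 8(iv), each iteration multiplies $\mu_G(Q)$ by at most $O(k^{-2})\le1/k$. A nonempty $Q$ has $1/k\le\mu_G(Q)\le3n^c$, so there are at most $N$ iterations. By (I2) with $S=C$ and Lemma 8(i), the new clusters satisfy
$$\sum_CG(C)=O(K\mu_G(Q)),\tag{8}$$
where $Q$ is the input set.

**The tree of a new cluster $C$.** Use Lemma 6 to retract the tree of Lemma 8 onto $C$, obtaining $T^0$. Lemma 8(iii) gives $H_C(x)=O(T^0(x))$. Apply Lemma 8(iii) and Lemma 7(c) to the side of $x$ with smaller $b$-weight. This gives $\mathbb E\,T^0(x)=O(\lambda)H_C(x)$.

Choose $o_C\in C$ with probability proportional to $b$. For each edge of $T^0$, let $S$ be its side not containing $o_C$, and reset its capacity to $\kappa^*(H_C(S)+b(S))$. The result is $T_C$. All its capacities are at least $1/k$.

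Property (T1) follows by routing along the tree the edges of $H_C$, and $b(v)$ units from each $v$ to $o_C$.

For (T2), fix $T^0$ and an edge with sides $S_0,S_1$. Over the choice of centre,
$$\mathbb E\,b(S)=\frac{2b(S_0)b(S_1)}{b(C)}\le2\kappa_0H_C(S_0).$$
Also $H_C(S_0)=O(T^0(S_0))$, and $T^0(S_0)$ is the old capacity of the edge. So each capacity grows by a factor $O(1)$ in expectation.

**Pruning a cluster in a batch.** Let $D_C$ be the witness edges whose paths contain a deleted edge. Let $d(v)$ be the capacity inserted at $v$. Apply Lemma 7 with $\kappa=\kappa_h$, obtaining $P_C$. Retract $T_C$ onto $C\setminus P_C$ if that set is nonempty.

Write primes for the state after the batch. Lemma 7(c) preserves (I1). Lemma 7(b) preserves (I2), because
$$G'(S)\le\kappa_h\big(H_C(S)+d(S)+b(S)\big)\le2A\kappa_h\big(H'_C(S)+b(S)\big).$$
Property (T1) persists because $T_C'(x)=T_C(x\circ\pi)$. Property (T2) persists with an extra factor $16A$: apply Lemmas 6 and 7(c) to the lighter side of $x$. Over $B$ batches this factor is $O(1)$.

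### The algorithm

We keep disjoint *active* clusters that cover all non-isolated vertices. Each active cluster contains its centre. Let $f$ map every vertex of an active cluster to its centre, and fix all other vertices.

Let $G^+$ be the image of $G$ under $f$, keeping parallel edges and dropping loops. Let $F$ be the union of the trees of the active clusters.

We are given $M$ such that $|G|\le(B+1)M$ at all times. Put $M^+=M/\sqrt k$. Initially we call Build on all non-isolated vertices. A batch is processed as follows.

1. Prune the active clusters. Those with $D_C=\emptyset$ and $d(C)=0$ need no work.
2. *Dissolve* (deactivate) every cluster whose centre was pruned.
3. Call Build on the set $Q$ of non-isolated vertices that lie in no active cluster.
4. Update $G^+$, treating a moved edge as a deletion and an insertion.
5. If the changes in step 4 have total capacity above $M^+$, *rebuild*: dissolve all clusters containing a non-isolated vertex, call Build on all non-isolated vertices, and recompute $G^+$.

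**Lemma 9.** Initially and after each batch, the following hold for every labelling $x$.

- (a) $G(x)\le G^+(x)+F(x)$.
- (b) $\mathbb E\,G^+(x)=O(G(x))$ and $\mathbb E\,F(x)=O(\lambda G(x))$.
- (c) $|G^+|\le(B+1)M^+$.
- (d) A batch of total capacity $t$ takes expected time $\mathrm{poly}(k)\,t$. It changes $G^+$ by a batch of expected total capacity $O(Kt)$.
- (e) Every vertex that is non-isolated in $F$ or in $G^+$ is non-isolated in $G$.

Initialization takes expected time $\mathrm{poly}(k)(m+n)$.

*Proof.* For the analysis, let every cluster ever created continue to be pruned in all later batches, even after it is dissolved. Its data $(C,H_C,b)$ then depend only on their values and paths at creation, and on the fixed batches. In particular, conditioned on the history before its private coins are drawn, these data are deterministic. We bound sums over active clusters by sums over all clusters, and apply this conditioning to each term.

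Let $\mathrm{load}(e)$ be the total weight of all witness edges of clusters ever created whose paths use $e$. There are at most $(2B+1)N$ calls to Lemma 8. Given the past, each adds $O(u_e)$ in expectation. So $\mathbb E\,\mathrm{load}(e)=O(u_e)$.

A witness edge cut by $x$ has a cut edge on its path. By (I1),
$$\mathbb E\sum_{\text{all }C}H_C(x)=O(G(x)).\tag{9}$$

**(a)** For a cluster containing its centre, put $S_C=\{v\in C:x_v\ne x_{o_C}\}$. An edge inside an active cluster $C$ vanishes in $G^+$, and it is cut by $x$ exactly when it leaves $S_C$. Any other edge has the same status in $G$ and $G^+$, unless it leaves some $S_C$. By (I2),
$$|G(x)-G^+(x)|\le\sum_{\text{active }C}G(S_C)\le\kappa^*\sum_{\text{active }C}\big(H_C(x)+b(S_C)\big).\tag{10}$$
By (T1), the right side is at most $F(x)$.

**(b)** Let $C_0,C_1$ be the two sides of $x$ in the current set $C$. Let $C^{\rm init}\supseteq C$ be the set from which the centre was drawn. Over the private coins,
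$$\mathbb E\big[1_{o_C\in C}\,b(S_C)\big]=\frac{2b(C_0)b(C_1)}{b(C^{\rm init})}\le2\kappa^*H_C(x).$$
With (9) and (10), this proves the first bound. The second follows from (T2) and (9).

**(c)** After initialization or a rebuild, (8) gives $|G^+|=O(K|G|/k)\le M^+$. Every other batch adds at most $M^+$.

**(d)** The load bound gives $\mathbb E\sum_C|D_C|=O(t)$. Each vertex has belonged to at most $2B+1$ clusters, so $\sum_Cd(C)=O(t)$. By Lemma 7(a),
$$\mathbb E\sum_{\text{all }C}\big(b(P_C)+H_C(P_C)\big)=O(t).\tag{11}$$
Here and below, $C$, $H_C$ and $G$ refer to the state before the batch.

Put $Q_C=C$ if $o_C\in P_C$, and $Q_C=P_C$ otherwise. For an active cluster, $Q_C$ is the set of vertices it releases. The event $o_C\in P_C$ has probability $b(P_C)/b(C^{\rm init})$. Hence $\mathbb E\,b(Q_C)\le2b(P_C)$. Also $H_C(Q_C)\le H_C(P_C)$, since $H_C(C)=0$. By (7) and (11),
$$\mathbb E\sum_{\text{active }C}\mu_G(Q_C)=O(t).$$

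Up to vertices that are now isolated, $Q$ is the union of these sets and some previously isolated vertices. Subadditivity gives $\mathbb E\,\mu_{G'}(Q)=O(t)$.

Apart from the batch itself, only edges with an end in $Q$ change their images. Their old non-loop images have capacity at most $\sum_{\text{active }C}G(Q_C)$. Their new non-loop images have capacity $O(K\mu_{G'}(Q))$, by (8). So step 4 changes expected capacity $O(Kt)$.

The running time has four parts.

- Each edge $e$ stores the list of witness edges routed through it. This list has length at most $\mathrm{load}(e)/\eta$. So finding the sets $D_C$, and applying Lemma 7, takes expected time $\mathrm{poly}(k)\,t$.
- The number of edges of $T_C$ at $v$ is at most $kT_C(\{v\})$. By (T2), its expectation is at most $\mathrm{poly}(k)\,b(v)$. So (11) pays for the retractions.
- Dissolving $C$ takes time $\mathrm{poly}(k)\,b(C)=\mathrm{poly}(k)\,b(Q_C)$.
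- At most $k\mu_{G'}(Q)$ edges are incident to $Q$. This pays for steps 3 and 4.

A rebuild takes expected time $\mathrm{poly}(k)M^+$ and changes capacity $O(M^+)$. It occurs only when step 4 has already changed capacity above $M^+$. Both bounds therefore survive step 5.

**(e)** In a cluster with at least two vertices, linkedness gives every vertex a witness edge, and hence an edge of $G$. This covers $F$, and the centres of such clusters. The centre of a singleton cluster has an edge in $G^+$ only if it has one in $G$.

The initialization time follows from Lemmas 6–8. ∎

## 6. Proof of Theorem 1

**Stacking the levels.** First suppose there are at most $B$ batches. Put $G_0=G$. For $0\le i<2N$, run Section 5 on $G_i$ with $M=n^ck^{-i/2}$ and independent coins. Let $F_i$ be its forest, and put $G_{i+1}=G_i^+$. No $G_i$ has more edges or more total capacity than $G$.

By Lemma 9(c), every level satisfies its assumption on $M$, and $|G_{2N}|<1$. So $G_{2N}$ has no edges. Define
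$$T=F_0\cup\dots\cup F_{2N-1}.$$

We show by downward induction that $\bigcup_{l\ge i}F_l$ is a forest touching only non-isolated vertices of $G_i$. The forest $\bigcup_{l>i}F_l$ touches only non-isolated vertices of $G_{i+1}$, and these are centres at level $i$. Each tree of $F_i$ contains exactly one centre, so attaching it creates no cycle. Lemma 9(e) completes the step.

A path in $T$ uses at most two cluster trees per level. Each of these has hop diameter at most $2\log_2k$. So $T$ has hop diameter $O(\lambda)$.

Summing Lemma 9(a) over the levels gives $G(x)\le T(x)$.

The input of level $i$ depends only on the updates and on the coins of levels below $i$. We may therefore condition on these and apply Lemma 9. Part (b) gives $\mathbb E\,G_i(x)\le O(1)^i\,G(x)=O(G(x))$, and so
$$\mathbb E\,T(x)=\sum_iO(\lambda)\,\mathbb E\,G_i(x)=O(\lambda G(x)).$$
By part (d), a batch of capacity $t$ takes expected time $\mathrm{poly}(k)\,O(K)^{2N}t$. This is $\mathrm{poly}(k)\,t$, because $O(K)^{2N}\le K^{4N}\le k^{8(c+5)}$.

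**From batches to single updates.** Restart every $k^N\ge n^{c+4}$ updates, which has amortized cost at most $\mathrm{poly}(k)$.

Between restarts, write the number of updates so far in base $k$, as $\sum_{p<N}z_pk^p$. Split these updates, oldest first, into blocks of sizes $z_{N-1}k^{N-1},\dots,z_0$. We maintain the state obtained by processing the net effect of each block as one batch.

When a new update arrives, let $p$ be the lowest position with $z_p<k-1$. Undo the batches at positions $0,\dots,p$, using a log of memory writes. Then process the new block at position $p$ with fresh coins.

At any fixed time, the state is distributed as after at most $N$ fixed batches. The guarantees above therefore hold. Each update belongs to at most $kN$ processed blocks, and undoing a batch costs no more than processing it. So an update of $e$ costs $\mathrm{poly}(k)\,u_e$ in amortized expectation. Choosing $c_1$ large makes $\mathrm{poly}(k)\le n^\varepsilon$. ∎

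**Optimality of $\log n$.** The unit-length diamond graphs have two properties [14]. Their metric $d$ is within a constant factor of a nonnegative combination of cut metrics. Yet every dominating tree metric stretches their $m$ edges by $\Omega(\log n)$ on average.

Suppose a random tree $T$ on such a graph $G$ satisfies $T(S)\ge G(S)$ and $\mathbb E\,T(S)\le\alpha G(S)$ for all $S$. Summing over the cut metrics shows that $\mathbb E\sum_{vw\in T}u_T(vw)d(v,w)$ is at most an absolute constant times $\alpha m$.

Now give each tree edge $vw$ the length $d(v,w)$. Domination on the cuts defined by single tree edges shows that the same sum is at least $\sum_{e\in G}d_T(e)=\Omega(m\log n)$. Hence $\alpha=\Omega(\log n)$.

## 7. Consequences

**Proof of Corollary 2.** Round the capacities up to integers, losing a factor at most two. Run $\Theta(\log n)$ independent copies of Theorem 1 with parameter $\varepsilon/2$. By Markov's inequality, each copy preserves a fixed cut within twice the expected bound with probability at least $1/2$. So some copy does with high probability. For the last assertion of the corollary, take $\varepsilon=(\log\log n)^{-c''}$ with $c''>0$ a small constant.

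An $s$–$t$ query returns the least capacity on the $s$–$t$ paths of the forests, or zero if there is no such path. Dynamic trees [23] support this in logarithmic time per forest.

The sparsest cut of a tree is attained at a single edge. Indeed, root the tree at a centroid. The side of any cut that avoids the root is covered by the subtrees below the cut edges, and each of those has at most $n/2$ vertices.

We therefore keep subtree sizes, and a heap of the sparsities of the edges. A disconnected forest gives the value zero. We apply forest deletions before insertions, so that the hop diameter stays $O(\lambda)$. Each link or cut then changes $O(\lambda)$ entries. We return the minimum over all copies. ∎

**Proof of Corollary 3.** Run the algorithm of [10] with $L-1$ levels and $j=\lceil n^{2/(L+1)}\rceil$. Its update time is
$$(n/j)^{2/(L-1)}\mathrm{polylog}(n)\le n^{2/(L+1)}\mathrm{polylog}(n).$$
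Each core has $\tilde O(j)$ edges and a polynomial capacity ratio.

After every update, scale and round the capacities of each core. Sample $\Theta(\log n)$ forests for it, using the static case of Theorem 1 with parameter $\varepsilon/2$. This takes expected time $O(jn^{\varepsilon})$ in total.

Replacing a core by one of its samples turns the $O(j)$-tree into a forest, and no cut decreases. For a fixed cut, with high probability some sample increases it by a factor $O_\varepsilon(\log n)$ at most. ∎

**Proof of Theorem 4.** Let $\nu$ be the current $s$–$t$ minimum cut value. We first estimate $\nu$ in time $(1+\nu)\,\mathrm{poly}(k)$. Run the construction with $c+1$ in place of $c$, to leave room for two auxiliary edges.

Given an integer $\psi\le2n^c$, add new vertices $s^*,t^*$ and edges $ss^*,tt^*$ of capacity $\psi$. Process this as one extra batch, which is allowed since $B=N+1$. Make two changes at every level: never put $s^*$ or $t^*$ into $Q$, and omit step 5.

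Parts (b) and (d) of Lemma 9 remain valid. Inequality (10) is unaffected by vertices that $f$ fixes. All edges at $s^*$ and $t^*$ belong to the batch, so excluding these vertices raises $\mu(Q)$ by at most twice the batch capacity.

The graph $G_{2N}$ was empty, so it now has expected total capacity $\mathrm{poly}(k)\,\psi$. Compute its $s^*$–$t^*$ minimum cut value $\nu_\psi$ in almost-linear time [4], and undo the batch.

The graph $G_{2N}$ is the image of the augmented graph under a map fixing $s^*$ and $t^*$. Hence $\nu_\psi\ge\min\{\psi,\nu\}$. Applying Lemma 9(b) at all levels to a fixed minimum $s$–$t$ cut gives $\mathbb E\,\nu_\psi=O(\nu)$.

Take the minimum over $\Theta(\log n)$ copies. Then, for a constant $\alpha$, with high probability $\nu_\psi\le\alpha\nu$ for all $\psi$ and at all times. Try $\psi=1,2,4,\dots$ until $\nu_\psi<\psi$, and return $\tilde\nu=\nu_\psi$. If $\psi$ exceeds $2n^c$, compute $\nu$ directly. We obtain $\nu\le\tilde\nu\le\alpha\nu$, and the search stops at $\psi=O(1+\nu)$.

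To maintain the estimate, let $g$ be the largest power of two not exceeding $\max\{1,\tilde\nu/2\alpha\}$. Recompute at the next time divisible by $g$. Each update changes $\nu$ by at most one, so until then $\nu$ stays within a factor two of its old value.

On the high-probability event, we recompute only at times $z$ for which $1+\nu=O(g_z)$, where $g_z$ is the largest power of two dividing $z$. This set of times does not depend on the coins, so we may sum the expected costs over it. Since $\sum_{z\le Z}g_z=O(Z\log 2Z)$, the expected amortized cost is $\mathrm{poly}(k)$. The failure event has arbitrarily small inverse-polynomial probability and polynomial cost, so it contributes negligibly. ∎
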